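\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=3cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{quest}[lemma]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}

\title{Closing the cusps of arithmetic hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every dimension $n\geq 3$, compact pieces of finite covers of any cusped arithmetic hyperbolic $n$--manifold can be reassembled into a closed hyperbolic manifold. In particular, $\SO(n,1;\Q)$ contains cocompact lattices for all $n$. The proof combines a sparse random arrangement of hyperplanes, a rational dilation, and a periodic colouring.
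\end{abstract}

\maketitle

\section{Introduction}

Martelli's survey \cite{M} singles out Dehn filling as the great advantage of dimension three: when $n\geq4$, no deformation of a hyperbolic $n$--manifold closes its cusps \cite{GR}. The cusps also leave a mark on the topology. A closed hyperbolic $4$--manifold has signature zero, whereas Kolpakov, Riolo and Tschantz \cite{KRT} realised every integer as the signature of a cusped arithmetic one. By a formula of Long and Reid \cite{LR}, the signature is a sum of contributions from the cusps, and these vanish in a suitable finite cover. One may ask whether, once finite covers are allowed, the cusps themselves can be disposed of. For arithmetic manifolds they can, in every dimension.

\begin{thm}\label{thm:closing}
Let $M$ be a cusped arithmetic hyperbolic manifold of dimension $n\geq3$. There are finitely many compact manifolds with boundary, each cut out of a finite cover of $M$, which have finite covers that glue isometrically along their boundaries to form a closed hyperbolic manifold.
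\end{thm}

Hyperbolic manifolds without boundary are complete and of finite volume, and are called \emph{cusped} if they are not compact. For a rational quadratic form $q$ of signature $(n,1)$, we write $\SO^+(q)$ for the group of orientation-preserving isometries of the associated hyperboloid $\Hy^n$. A cusped manifold is arithmetic if its group is commensurable with some $\SO^+(q,\Z)$. The form $q$ is then isotropic, a condition that is automatic for $n\geq4$.

Theorem \ref{thm:closing} is part of a more precise statement, which shows that inverting one prime is enough.

\begin{thm}\label{thm:main}
Let $q$ be an isotropic rational form of signature $(n,1)$ with $n\geq3$, and let $\Lambda<\SO^+(q,\Z)$ be convex cocompact. For every sufficiently large prime $p$, the group $\SO^+(q,\Z[1/p])$ contains the fundamental group of a closed hyperbolic $n$--manifold. This manifold is obtained as in Theorem \ref{thm:closing}, and its group contains a finite-index subgroup of $\Lambda$.
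\end{thm}

For $n=2$, cocompact lattices with rational entries are found by deformation \cite{T}. For $n\geq4$ we know of no earlier cocompact lattice in any $\SO^+(q,\Q)$. The constructions of Gromov and Piatetski-Shapiro \cite{GPS}, Agol \cite{A1}, and Belolipetsky and Thomson \cite{BT} cut along totally geodesic hypersurfaces, and they obtain closed manifolds by starting from closed ones. The same is true of the recent gluings in \cite{DV}. Indeed, for $n\geq5$ every totally geodesic hypersurface of a cusped arithmetic manifold is itself cusped (cf.\ \cite{S}). The hypersurfaces that we cut along are closed, and are not totally geodesic.

\subsection{Consequences and questions}

A lattice is \emph{quasi-arithmetic} if it lies, up to finite index, in the group of rational points of an algebraic group that defines arithmetic lattices. For an arithmetic lattice, that algebraic group decides whether the quotient is compact. For quasi-arithmetic lattices this now fails in every dimension.

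\begin{cor}\label{cor:rational}
For every $n\geq3$, the group $\SO(n,1;\Q)$ contains infinitely many pairwise incommensurable cocompact lattices. In particular, there are closed hyperbolic manifolds with adjoint trace field $\Q$ in every dimension.
\end{cor}

In odd dimensions, skew-Hermitian forms over quaternion algebras already give closed arithmetic manifolds with trace field $\Q$, though not inside $\SO(n,1;\Q)$. In even dimensions $n\geq4$, no closed arithmetic manifold has this trace field.

Kolpakov, Reid and Slavich \cite{KRS} embed arithmetic manifolds geodesically in arithmetic manifolds of one dimension higher. For a closed $3$--manifold defined by a rational quadratic form, such an ambient manifold necessarily has cusps. These can now be avoided.

\begin{cor}\label{cor:embed}
Every closed arithmetic hyperbolic $3$--manifold defined by a rational quadratic form has a finite cover that embeds totally geodesically in a closed hyperbolic $4$--manifold.
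\end{cor}

Our method passes to covers of uncontrolled degree. It therefore does not decide the questions of \cite{KRT} on the exact values of the Euler characteristic and the signature. It does suggest the following ones.

\begin{quest}
Can one close all the cusps of an arithmetic manifold but one, leaving that cusp unchanged? For oriented $4$--manifolds, the $\eta$--invariant of the remaining cusp must be an integer \cite{LR}.
\end{quest}

\begin{quest}
What is the least Euler characteristic of a closed hyperbolic $4$--manifold with trace field $\Q$?
\end{quest}

\subsection{On the proof}

We construct a sparse arrangement of hyperplanes that misses a few cusps altogether, and cuts all the others into bounded cells. It splits a finite cover $M_0$ of $M$ in two parts. The first, $U$, is a thin neighbourhood of the arrangement and of the cusps that it enters. The second, $Y$, is everything else.

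A rational dilation provides two more coverings $M_0\to M$, of the same degree $N$. Under the first, the cusps of $Y$ cover each cusp of $M$ almost $N$ times. Under the second, the same holds for $U$. Together, $Y$ and $U$ cover each cusp almost $2N$ times, but they cover the thick part only about $N$ times. This leaves enough room to embed covers of $Y$ and $U$ disjointly in a cover of $M$, in such a way that they fill all the cusps. What remains is compact. Its boundary consists of covers of $\partial Y=\partial U$, seen equally often from either side, and so it can be glued to itself after passing to further covers.

Several ideas are borrowed. Regluing by elements of the commensurator is in the spirit of \cite{GPS,A1}, and our dilation is the passage to a neighbouring lattice in Kneser's sense. In dimension three, Masters and Zhang \cite{MZ} and Baker and Cooper \cite{BC} obtained closed surfaces without parabolics from crossing families of cusped surfaces. Colouring nearby walls differently, and matching boundaries by means of the malnormal special quotient theorem, come from the work of Agol \cite{A2} and Wise \cite{W}.

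\subsection{Structure of the paper}

Section \ref{sec:prelim} collects facts on cusps, finite covers and sparse families of convex sets. The results stated above are proved in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Cusps}\label{sec:cusps}

A rational change of basis alters the groups in Theorem \ref{thm:main} only up to commensurability. So we assume that
$$q(y)=\langle y,y\rangle=q_0(y')-2y_0y_n,\qquad y=(y_0,y',y_n),$$
where $q_0$ is positive definite, integral and even. Put $L=\Z^{n+1}$, with basis $e_0,\dots,e_n$, and $G=\SO^+(q,\Z)$.

A \emph{cusp vector} is a primitive isotropic vector $x\in L$ in the positive cone. There are finitely many $G$--orbits of them. Given $x$, choose a real isotropic vector $x^*$ with $\langle x,x^*\rangle=-1$, and write the points of $\Hy^n$ as
$$y=t^{-1}\left(x^*+u+\tfrac12(|u|^2+t^2)\,x\right),\qquad u\in E_x=\{x,x^*\}^\perp,\quad t>0.$$
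These are upper half-space coordinates with $x$ at infinity, and the \emph{height} is $t=t_x(y)=-1/\langle x,y\rangle$. The following facts are direct computations.

\begin{enumerate}
\item[(F1)] Let $v\in L$ with $q(v)>0$. If $\langle v,x\rangle\neq0$, the hyperplane $v^\perp$ is a hemisphere of radius at most $\sqrt{q(v)}$. Otherwise $v=\bar v+sx$ with $\bar v\in E_x$, and $v^\perp$ is vertical with \emph{trace} $\{\langle \bar v,u\rangle=s\}\subset E_x$. In this case we say that it \emph{passes through} $x$.
\item[(F2)] If $a\in\SO^+(q,\Q)$ and $a^{-1}x=\mu\tilde x$ for a cusp vector $\tilde x$, then $a$ induces a similarity $E_{\tilde x}\to E_x$. It divides lengths and heights by $\mu$.
\item[(F3)] The translations by the even lattice $L_x=(L\cap x^\perp)/\Z x\subset E_x$ belong to $G$. Those by $\ell L_x$ are congruent to the identity modulo $\ell$.
\item[(F4)] For $h\geq2$, the horoballs $\{t_x\geq h\}$ are at distance at least $\log(h^2/2)$ from each other.
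\end{enumerate}

We fix $T$ such that every $L_x$ has a basis $w_1,\dots,w_{n-1}$ in which all the numbers $q(w_a)$ and $q(w_a+w_b)$ are at most $T$.

\subsection{Finite covers}

We use the following theorem of Bergeron, Haglund and Wise \cite{BHW}.

\begin{thm}\label{thm:bhw}
Every geometrically finite subgroup of $G$ is an intersection of subgroups of finite index.
\end{thm}

Subgroups $\Pi_1,\dots,\Pi_s$ of $\Pi$ form a \emph{malnormal} collection if $\Pi_a\cap\gamma\Pi_b\gamma^{-1}$ is trivial for $\gamma\in\Pi$, except when $a=b$ and $\gamma\in\Pi_a$.

\begin{prop}\label{prop:covers}
Let $\Pi<G$ be torsion-free and convex cocompact, and let $\Pi_1,\dots,\Pi_s$ be a malnormal collection of convex cocompact subgroups. There are finite-index subgroups $\dot\Pi_a<\Pi_a$ with the following property. Given finite-index subgroups $\Theta_a\triangleleft\Pi_a$ contained in $\dot\Pi_a$, there is a finite-index subgroup $\Pi'\triangleleft\Pi$ with $\Pi'\cap\Pi_a=\Theta_a$ for all $a$.
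\end{prop}

\begin{proof}
Any two limit points of $\Pi$ are separated by a rational hyperplane $H$. The $\Pi$--orbit of $H$ is locally finite. Hence the subgroup of $\Pi$ preserving each side of $H$ is quasiconvex, and its limit set is the intersection of $\partial H$ with that of $\Pi$. By the criterion of Bergeron and Wise \cite{BW}, the hyperbolic group $\Pi$ acts properly and cocompactly on a CAT(0) cube complex. So it is virtually special \cite{A2}.

The malnormal special quotient theorem \cite{W,AGM} and the Dehn filling theorem \cite{O} now provide subgroups $\dot\Pi_a$ such that, for all $\Theta_a$ as above, the quotient $\Pi/\langle\!\langle\Theta_1,\dots,\Theta_s\rangle\!\rangle$ is virtually special and the finite groups $\Pi_a/\Theta_a$ embed in it. This quotient is residually finite. Let $\Pi'$ be the kernel of the map to a further finite quotient in which all the $\Pi_a/\Theta_a$ still embed.
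\end{proof}

\subsection{Sparse families}\label{sec:sparse}

Let $V\subset\Hy^n$ be closed and convex, and let $V^+$ denote its closed $1$--neighbourhood. Along a geodesic segment parametrised by $[0,l]$, the function $f=\sinh d(\cdot,V)$ satisfies
\begin{equation}\label{eq:sinh}
f(s)\leq e^{-s}f(0)+e^{s-l}f(l).
\end{equation}
Indeed, $f$ is the supremum of $0$ and of some linear functions $\langle v,\cdot\rangle$, which solve $f''=f$.

\begin{lemma}\label{lem:local}
There is a constant $c\geq1$ with the following property. Let $U=\bigcup V_\alpha^+$ be a locally finite union, where the $V_\alpha$ are closed and convex. Suppose that, for every closed ball $\beta$ of radius $c$, either $\beta$ lies in some $V_\alpha^+$, or the sets $V_\alpha$ with $V_\alpha^+\cap\beta\neq\emptyset$ have a common point. Then the components of $U$ are simply connected and $c$--quasiconvex.
\end{lemma}

\begin{proof}
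Give the universal cover of a component its path metric. Consider a geodesic of length at most $c$ in it, projecting to a path from $y$ to $z$. This path lies in a ball $\beta$ of radius $c$. If $\beta\subset V_\alpha^+$, the path is the segment $[y,z]$.

Otherwise the sets meeting $\beta$ have a star-shaped union. Choose $y_1\in V_\alpha$ and $z_1\in V_{\alpha'}$ within distance $1$ of $y$ and $z$, respectively. Since $V_\alpha$ meets $V_{\alpha'}$ and triangles are $1$--slim, $[y_1,z_1]\subset V_\alpha^+\cup V_{\alpha'}^+$. So the path is homotopic in $U$ to one of length at most $d(y,z)+4$.

Thus geodesics project to $c$--local $(1,4)$--quasigeodesics. For large $c$ these are $(\lambda,\lambda)$--quasigeodesics, with $\lambda$ independent of $c$ \cite[Chapter 3]{CDP}. If $c>\lambda^2$, a geodesic that projects to a loop has length at most $c$, and is then constant by the above. Hence the covering is trivial. Quasiconvexity follows from the Morse lemma, once $c$ exceeds the resulting constant.
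\end{proof}

We now fix the constants of the paper:
$$K=8(n+1)^2,\qquad r_m=10^mc,\qquad r=3r_K+1+2c.$$
Choose $\delta\in(0,1)$ such that $2\delta$ is smaller than any positive distance between hyperplanes $v^\perp,w^\perp$ with $v,w\in L$ and $0<q(v),q(w)\leq T$. Then choose $R\geq2r$ such that
\begin{equation}\label{eq:R}
2e^{-R/(4K+2)}\sinh r<\delta.
\end{equation}

Let $\{B_x\}$ be a locally finite family of closed horoballs, at distance more than $R$ from each other. Let $X$ be the complement of their interiors. A locally finite family $\cW$ of closed convex sets, called \emph{walls}, is \emph{sparse} if:
\begin{itemize}
\item every wall within distance $R$ of $B_x$ is a hyperplane through the centre of $B_x$;
\item every ball of radius $R$ centred in $X$ meets at most $K$ walls.
\end{itemize}

For a finite set $\sigma$ of walls, put $\rho_\sigma=\max_{H\in\sigma}d(\cdot,H)$. We call $\sigma$ a \emph{cluster} if $1\leq|\sigma|\leq K$ and $\rho_\sigma\leq r_{|\sigma|}$ at some point. To a cluster we attach the convex set $V_\sigma=\{\rho_\sigma\leq3r_{|\sigma|}\}$.

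\begin{lemma}\label{lem:clusters}
Let $\cW$ be sparse.
\begin{enumerate}
\item Let $\beta$ be a ball of radius $c$ centred in $X$, and let $\sigma,\tau$ be clusters, neither containing the other. If $V_\sigma^+$ and $V_\tau^+$ meet $\beta$, then $\sigma\cup\tau$ is a cluster and $\beta\subset V_{\sigma\cup\tau}$.
\item Consider a set of clusters which contains the union of two of its members whenever this union is a cluster. Let $U$ be the union of the corresponding sets $V_\sigma^+$ and of any set of horoballs $B_x$. Then the components of $U$ are simply connected and $c$--quasiconvex.
\item If a subfamily $\cV\subset\cW$ has connected union, this union is $r$--quasiconvex.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $m=\max(|\sigma|,|\tau|)$. On $\beta$ we have $\rho_{\sigma\cup\tau}\leq3r_m+1+2c\leq\min(r_{m+1},R)$. Hence $m+1\leq|\sigma\cup\tau|\leq K$, and the claim follows.

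(2) We check the hypothesis of Lemma \ref{lem:local}, regarding $B_x$ as the $1$--neighbourhood of a smaller horoball. Suppose first that $\beta$ meets some $B_x$. Then all the walls involved pass through $x$, and a point high above $\beta$ is the required common point.

Otherwise, by (1), we may suppose that the clusters involved form a chain $\sigma_1\subsetneq\dots\subsetneq\sigma_k$. Put $s_a=r_{|\sigma_a|}$, and choose $w_a$ with $\rho_{\sigma_a}(w_a)\leq s_a$. Set $z_k=w_k$. Obtain $z_a$ by moving from $z_{a+1}$ towards $w_a$ through distance $s_{a+1}$, stopping at $w_a$ if it is reached. By \eqref{eq:sinh} and downward induction, $\rho_{\sigma_a}(z_a)\leq s_a+1$. Therefore
$$\rho_{\sigma_a}(z_1)\leq s_a+1+(s_2+\dots+s_a)\leq3s_a$$
for every $a$, so $z_1$ is a common point.

(3) Apply (2) to the clusters contained in $\cV$, with no horoballs.
\end{proof}

\section{Proofs}\label{sec:proofs}

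We first deduce our results from the existence of a suitably coloured arrangement (Theorem \ref{thm:construction}). The arrangement is built in Section \ref{sec:construction}.

\subsection{The proof}\label{sec:theproof}

Let $C$ be the convex hull of the limit set of $\Lambda$. For a large prime $p$, define the dilation $g\in\SO^+(q,\Z[1/p])$ and the horoballs $B_x$ by
$$g(y_0,y',y_n)=(y_0/p,\ y',\ py_n),\qquad B_x=\{t_x\geq p^2\}.$$
As before, $X$ is the complement of the interiors of the $B_x$. Given a finite-index subgroup $\Gamma<G$, put
$$\Delta=\Gamma\cap g\Gamma g^{-1}\cap g^{-1}\Gamma g,\qquad \Delta^\pm=g^{\pm1}\Delta g^{\mp1}<\Gamma,\qquad I^\pm=\Gamma/\Delta^\pm.$$
The elements of the finite set $I^+\sqcup I^-$ are the \emph{labels}. A $\Delta$--invariant family of hyperplanes $\cA$ has a translate for each label:
$$\cA_i=\gamma g^{\pm1}\cA\qquad\text{for } i=\gamma\Delta^\pm.$$

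A \emph{chamber} of a family of hyperplanes is the closure of a component of its complement. A \emph{hole} is a chamber of $\cA_i$ with $i\in I^+$, and a \emph{cut} is a hyperplane of $\cA_j$ with $j\in I^-$. Holes and cuts remember their labels.

The groups $\Delta$ and $\Delta^-$ preserve $L\cap g^{-1}L=\{y\in L:p\mid y_0\}$. We may thus call $j=\gamma\Delta^-$ \emph{wide at $x$} if $p\nmid(\gamma^{-1}x)_0$.

\begin{thm}\label{thm:construction}
For all large $p$ there exist torsion-free finite-index subgroups $\Gamma'<\Gamma<G$, a non-empty $\Delta$--invariant family $\cA$ of hyperplanes $v^\perp$ with $v\in L$ and $0<q(v)\leq T$, and a $\Gamma'$--invariant colouring of the holes and cuts with finitely many colours, such that $\Gamma'$ fixes every label and the following hold.
\begin{enumerate}
\item[(i)] The union of the families $\cA_i$ is sparse.
\item[(ii)] If some hyperplane of $\cA_i$ passes through $x$, then the traces of $\cA_i$ divide $E_x$ into cells of bounded diameter.
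\item[(iii)] Distinct holes that meet have different colours. A hole and a cut have different colours if a point of $X$ lies in the hole and within distance $1$ of the cut. Two cuts within distance $1$ of a common point of $X$ have the same colour if and only if they have the same label.
\item[(iv)] For every cusp vector $x$ and colour $k$, either $B_x$ lies in the interior of a hole of colour $k$, or some cut of colour $k$ passes through $x$. In the second case, if a hole of colour $k$ meets $B_x$, then the label of that cut is wide at $x$.
\item[(v)] We have $C\subset X$, and $\gamma C\cap C=\emptyset$ for $\gamma\in\Gamma'\setminus\Lambda$. Some colour is carried by no hole or cut meeting $C$.
\end{enumerate}
\end{thm}

Let us assume this and prove Theorems \ref{thm:closing} and \ref{thm:main}. The properties persist when $\Gamma'$ is replaced by a finite-index subgroup, so we may suppose that $\Gamma'<\pi_1(M)$. By (i), every hyperplane or chamber meets $B_x$ in a \emph{column}, that is, in the part of $B_x$ lying over a convex subset of $E_x$.

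\medskip
\noindent\textbf{The regions.}
A \emph{shell} is a boundary component of a chamber. Its \emph{inner} side is the one containing the chamber. Distinct shells of the same chamber have disjoint outer sides.

Fix a colour $k$. By (iii), the holes of colour $k$ are disjoint from each other and from the cuts of colour $k$. Also by (iii), each connected component of $\bigcup\cA_j$ with $j\in I^-$ has a single colour, and different components of the same colour are disjoint, whatever their labels.

Let $P$ be a chamber of the family of all cuts of colour $k$. Remove from $P$ the interiors of the holes of colour $k$, and call each component $Z$ of the result a \emph{region} of colour $k$. Taking all colours together, we obtain:
\begin{itemize}
\item[$(*)$] Every shell of every $\cA_i$ occurs exactly once as a boundary component of a region, and there are no other boundary components. The region lies on the outer side if $i\in I^+$, and on the inner side if $i\in I^-$.
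\end{itemize}
By (ii) and (iv), $Z\cap B_x$ is contained in a column over a bounded cell, for every $x$. The bound is uniform, as there are finitely many $\Gamma'$--orbits of cusp vectors.

Let $\Pi_Z$ be the stabiliser of $Z$ in $\Gamma'$. The regions form an invariant locally finite family, and $X/\Gamma'$ is compact. So there are finitely many orbits of regions, and $\Pi_Z$ acts cocompactly on $Z\cap X$. Likewise, the stabiliser of a shell $S$ acts cocompactly on $S\cap X$.

\begin{lemma}\label{lem:malnormal}
The group $\Pi_Z$ and the stabilisers in it of the boundary components of $Z$ are convex cocompact. The stabilisers of two distinct boundary components intersect trivially.
\end{lemma}

\begin{proof}
Let $S$ be a shell of a chamber $Y$, and let $\cV_S$ be the family of hyperplanes supporting its facets. The union of $\cV_S$ is connected, and lies in the closure of the outer side of $S$. A segment with endpoints on $S$ lies in $Y$, and is within distance $r$ of $\bigcup\cV_S$ by Lemma \ref{lem:clusters}(3). So it is within distance $r$ of $S$.

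A segment with endpoints in $Z$ stays in $P$, and each of its excursions out of $Z$ starts and ends on the same shell. Hence $Z$ is also $r$--quasiconvex. Now suppose that the endpoints lie in $Z\cap X$, and that the segment penetrates $B_x$ to depth more than $r+1$. Its two points at depth $r+1$ are within distance $r$ of a column over a bounded cell. This bounds the depth of penetration. It follows that $Z\cap X$ is quasiconvex, and the same argument applies to $S\cap X$. This proves the first assertion.

Suppose that $\gamma\neq1$ preserves distinct boundary components $S_1,S_2$ of $Z$, which are shells of $Y_1,Y_2$. Here each $Y_a$ is either a hole or $P$. The element $\gamma$ is loxodromic, and its axis is a limit of segments with endpoints on $S_a$. So the axis lies in $Y_a$, and within distance $r$ of $\bigcup\cV_{S_a}$, for $a=1,2$. If $Y_1$ and $Y_2$ were both holes, they would be distinct, because $Z$ lies on the outer side of both shells. They would then be disjoint, which is absurd. We may therefore assume that $Y_2=P$.

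The horoballs are more than $R$ apart, so the axis contains a segment $J\subset X$ of length $R$. At most $K$ hyperplanes of the $\cA_i$ come within distance $r$ of $J$, each along a subinterval. Hence some subinterval of length $R/(2K+1)$ lies within distance $r$ of a single $H_1\in\cV_{S_1}$, and of a single $H_2\in\cV_{S_2}$. By \eqref{eq:sinh} and \eqref{eq:R}, its midpoint is within distance $\delta$ of both.

If $Y_1$ is a hole, this contradicts (iii). If $Y_1=P$, then (iii) shows that $H_1$ and $H_2$ have the same label $j$, and so $d(H_1,H_2)=0$ by the choice of $\delta$. The open half-spaces that they bound away from $P$ lie on the outer sides of $S_1$ and $S_2$, and are thus disjoint. Consequently $H_1$ and $H_2$ are asymptotic. Their common ideal point is rational, so it is given by a cusp vector $x$. By (ii), and since $n\geq3$, some hyperplane of $\cA_j$ through $x$ crosses both. It has colour $k$, and the open half-space that it bounds away from $P$ meets the outer sides of both $S_1$ and $S_2$. This is impossible, as that half-space is connected and misses $P$.
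\end{proof}

\noindent\textbf{The compact pieces.}
Consider the $\Delta$--invariant family of horoballs $g^{-1}\{t_x>p^5\}$. Each chamber of $\cA$ meets such a horoball either in the whole horoball, or in a column over a bounded cell, or not at all. Remove the columns of the second kind. Since $n\geq3$, a cell has connected boundary. So every shell $S$ of $\cA$ turns into a boundary component $\hat S$ of the truncated chamber, by cutting off its ends and capping them with horospherical cells. The stabiliser $\Delta_S<\Delta$ of the shell $S$, with its sides, acts cocompactly on $\hat S$.

Transport this truncation to each $\cA_i$. For $i\in I^+$ it takes place at height $p^5$. For $j=\gamma\Delta^-$, write $g^2\gamma^{-1}x=\mu\tilde x$ with $\tilde x$ a cusp vector. By (F2), the truncation at $x$ takes place at height $p^5/\mu$. We always have $\mu\leq p^2$, so this happens inside $B_x$. If $j$ is wide at $x$, then $\mu=p^{-2}$ and the height is $p^7$.

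We modify each region $Z$ accordingly. Suppose that $Z$ has colour $k$ and meets $B_x$. Then $P\cap B_x$ is the column over a cell of some $\cA_j$. The holes of colour $k$ meet it in disjoint columns over bounded cells lying in the interior of that cell, and by (iv) they can only be present if $j$ is wide. Fill in these columns above height $p^5$, and then cut off the whole column at the height prescribed for $j$. The two levels do not interfere, because $p^5<p^7$.

The result is a connected topological manifold with boundary $\hat Z$, on which $\Pi_Z$ acts freely and cocompactly. Its boundary components are those of $Z$, with each $\gamma g^{\pm1}S$ replaced by $\gamma g^{\pm1}\hat S$. The compact manifold $\hat Z/\Pi_Z$ is cut out of the finite cover $\Hy^n/\Gamma'$ of $M$.

\medskip
\noindent\textbf{The gluing.}
Choose representatives $S$ for the finitely many $\Delta$--orbits of shells of $\cA$, and representatives $Z$ for the $\Gamma'$--orbits of regions. Each boundary component of $\hat Z$ has the form $a\hat S$, with $a=\gamma g^{\pm1}$ and $\gamma\in\Gamma$. Its stabiliser in $\Pi_Z$ is $\Gamma'\cap a\Delta_Sa^{-1}$, which has finite index in $a\Delta_Sa^{-1}$.

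By Lemma \ref{lem:malnormal}, Proposition \ref{prop:covers} applies to each $\Pi_Z$ and the stabilisers of representatives of its boundary components. Only finitely many subgroups are involved. So we can choose finite-index subgroups $\Theta_S\triangleleft\Delta_S$ and $\Pi'_Z\triangleleft\Pi_Z$ such that $\Pi'_Z$ meets the stabiliser of each $a\hat S$ exactly in $a\Theta_Sa^{-1}$. Every boundary component of $\hat Z/\Pi'_Z$ is then a copy of some $\hat S/\Theta_S$.

Let $d$ be a common multiple of the indices $[\Pi_Z:\Pi_Z']$, and take $d/[\Pi_Z:\Pi'_Z]$ copies of each $\hat Z/\Pi'_Z$. Fix $S$ and a sign $\pm$. By $(*)$, the boundary components of the manifolds $\hat Z/\Pi_Z$ that come from $S$ and from labels in $I^\pm$ correspond to the double cosets
$$\Gamma'\,\backslash\,\Gamma\,/\,g^{\pm1}\Delta_Sg^{\mp1}.$$
Their degrees over $\hat S/\Delta_S$ add up to $[\Gamma:\Gamma']$, \emph{for either sign}. In our collection, $\hat S/\Theta_S$ therefore appears exactly $d\,[\Gamma:\Gamma']/[\Delta_S:\Theta_S]$ times with the manifold on its outer side, and the same number of times with the manifold on its inner side.

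Pair these copies and glue them by the identity. Near each seam, the result is isometric to a neighbourhood of $\hat S/\Theta_S$ in $\Hy^n/\Theta_S$. We obtain a closed manifold with charts in $\Hy^n$ and transition maps in $\langle\Gamma,g\rangle<\SO^+(q,\Z[1/p])$. Being closed, it is complete. So the holonomy of each component is a torsion-free cocompact lattice.

Finally, by (v), the set $C$ lies in some $\hat Z$, and $C/(\Lambda\cap\Pi_Z')$ embeds in $\hat Z/\Pi_Z'$. The subgroup $\Lambda\cap\Pi_Z'$ has finite index in $\Lambda$. A component containing this piece satisfies Theorems \ref{thm:closing} and \ref{thm:main}. \qed

\begin{proof}[Proof of Corollary \ref{cor:rational}]
Apply Theorem \ref{thm:main} to the standard form. The lattice obtained from $p$ has adjoint traces in $\Z[1/p]$. If the lattices obtained from two different primes were commensurable, a finite-index subgroup would have integral adjoint traces. By \cite{V} it would be commensurable with a subgroup of $\SO(n,1;\Z)$, necessarily of finite index. But $\SO(n,1;\Z)$ is not cocompact.
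\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:embed}]
If the $3$--manifold is defined by the form $f$, let $q=f\oplus\langle1\rangle$, and let $\Lambda$ be the intersection of its group with $\SO^+(f,\Z)$. Then $C=\Hy^3$, and we have just seen that $C/(\Lambda\cap\Pi_Z')$ embeds in the closed manifold.
\end{proof}

\subsection{The construction}\label{sec:construction}

We now prove Theorem \ref{thm:construction}. Throughout, $p$ is a large prime, and asymptotic notation refers to $p\to\infty$ with $q$ and $\Lambda$ fixed. In particular, $p>T$ and $p\nmid2\det q_0$. Choose a prime $\ell$ with
$$p^{20(n+1)}<\ell<2p^{20(n+1)},$$
and let $\Gamma<G$ be the principal congruence subgroup of level $\ell$, which is torsion-free.

\medskip
\noindent\textbf{The arrangement.}
Let $\Sigma\subset L$ be the set of vectors whose coordinates are at most $p^4$ in absolute value. It injects into $L/\ell L$, and $|\Sigma|\leq\ell^{1/4}$.

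\begin{lemma}\label{lem:random}
There is a set $\Omega\subset L/\ell L$ that meets every affine line in at least one and at most $\log^2\ell$ points, and satisfies $|\Omega\cap A\Sigma|<K/2$ for all $A\in\mathrm{GL}(L/\ell L)$.
\end{lemma}

\begin{proof}
Include each point independently with probability $\pi=(2n+3)\log\ell/\ell$. There are at most $\ell^{2n+2}$ lines. A given line is missed with probability at most $\ell^{-2n-3}$. It contains $m=\lceil\log^2\ell\rceil$ or more chosen points with probability at most $(e\pi\ell/m)^m$, which decays faster than any power of $\ell$. There are at most $\ell^{(n+1)^2}$ maps $A$, and each violates the last condition with probability at most $(\pi|\Sigma|)^{K/2}\leq\ell^{-K/4}=\ell^{-2(n+1)^2}$. The sum of all these probabilities tends to $0$.
\end{proof}

Define
$$\cA=\{\,v^\perp\ :\ v\in L,\quad 0<q(v)\leq T,\quad p\nmid v_0,\quad v\bmod\ell\in\Omega\,\}.$$
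Each condition on $v$ is preserved by $\Delta$.

\begin{lemma}\label{lem:sparse}
The union of the $\cA_i$ is sparse, and a ball of radius $R$ centred in $X$ meets fewer than $K$ of its hyperplanes.
\end{lemma}

\begin{proof}
Each hyperplane has a normal vector $\nu=\gamma\,pg^{\pm1}v\in L$, with $\gamma\in\Gamma$ and $v$ as above. We have $q(\nu)\leq p^2T$, and $\nu\bmod\ell\in pg^{\pm1}\Omega$. By (F1), the hyperplanes that do not pass through $x$ stay below height $p\sqrt T$. So they are more than $R$ away from $B_x$. The horoballs are more than $R$ apart by (F4).

Fix $o\in\Hy^n$. Every point of $X$ is within distance $2\log p+O(1)$ of $ho$ for some $h\in G$. If $\nu^\perp$ meets the ball of radius $R$ about that point, then $|\langle h^{-1}\nu,o\rangle|=O(p^3)$. The form $q+2\langle\cdot,o\rangle^2$ is positive definite, so $\nu\in h\Sigma$. By Lemma \ref{lem:random}, there are fewer than $K/2$ such vectors for each sign.
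\end{proof}

Call a cusp vector \emph{special} if it is proportional to $e_n$ modulo $p$.

\begin{lemma}\label{lem:traces}
No hyperplane of $\cA$ passes through a special cusp vector. If $x$ is not special, each ball of radius $\ell$ in $E_x$ meets $O(\log^2p)$ traces of $\cA$. Moreover, $L_x$ has a basis of vectors of norm at most $T$, such that the traces orthogonal to each basis vector are spaced at most $O(\ell)$ apart. In particular, the cells have diameter $O(\ell)$.
\end{lemma}

\begin{proof}
The first claim holds because $\langle v,e_n\rangle=-v_0$ is prime to $p$. Let $x$ be non-special. There are $O(1)$ vectors $w\in L_x$ with $q(w)\leq T$. The lifts $v+kx$ of such a $w$ run through an affine line modulo $\ell$. So, among any $\ell$ consecutive values of $k$, at least one and at most $\log^2\ell$ give a residue in $\Omega$. With (F1), this yields the bound on the number of traces.

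Take the basis $w_1,\dots,w_{n-1}$ of Section \ref{sec:cusps}. If $p\nmid x_0$, then at least one of $v+kx$ and $v+(k+\ell)x$ has first coordinate prime to $p$, so this basis will do. If $p\mid x_0$, then $v\mapsto v_0\bmod p$ is a well-defined functional on $L_x$. It is non-zero, since $x$ is not special. Suppose that it does not vanish on $w_1$. For each $a>1$ it is non-zero on $w_a$ or on $w_a+w_1$, and these choices, together with $w_1$, form the required basis.
\end{proof}

This gives (i) and, by (F2), also (ii).

\medskip
\noindent\textbf{Counting labels.}
The groups $\Delta^+$ and $\Delta^-$ have the same covolume, so $|I^+|=|I^-|$. Call this number $N$. A label $i$ is \emph{free at $x$} if no hyperplane of $\cA_i$ passes through $x$. The \emph{owners} at $x$ are the labels in $I^+$ that are free at $x$, and the labels in $I^-$ that are not.

\begin{lemma}\label{lem:count}
\begin{enumerate}
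\item The number $D$ of owners at $x$ does not depend on $x$.
\item All but $O(N/p)$ labels in $I^+$ are free at $x$, and all but $O(N/p)$ labels in $I^-$ are wide at $x$. Wide labels are not free. Hence $D=2N-O(N/p)$.
\item If $i$ is not free at $x$, the traces of $\cA_i$ in $E_x$ are those of $\cA$ at a non-special cusp vector, scaled by a factor $\lambda_i$. We have $\lambda_i\in\{1,1/p\}$ if $i\in I^+$, and $\lambda_i=p$ if $i$ is wide.
\item A given hyperplane belongs to $\cA_i$ for only $O(N/p)$ labels $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Xi$ be the set of primitive isotropic vectors of $L/p^2L$, up to units. We claim that $\Gamma$ is transitive on $\Xi$. By (F3), its reduction modulo $p^2$ contains all the translations
$$(y_0,y',y_n)\mapsto\left(y_0+\langle y',w\rangle+\tfrac12q_0(w)y_n,\ y'+y_nw,\ y_n\right),$$
and those with the roles of $y_0$ and $y_n$ exchanged. The former are transitive on the points with $p\nmid y_n$, and the latter on those with $p\nmid y_0$. These two sets intersect. Any other point has $p\nmid y'$, and a translation makes its first coordinate a unit. This proves the claim.

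Consequently, for $\gamma$ uniformly distributed in a deep finite quotient of $\Gamma$, the vector $z=\gamma^{-1}x$ is uniformly distributed in $\Xi$. Its reduction is uniformly distributed on the projective quadric over $\mathbb F_p$. That quadric has at least $p^{n-1}$ points, and each hyperplane section has $O(p^{n-2})$.

The behaviour of $\gamma g^{\pm1}\cA$ at $x$ is that of $\cA$ at the cusp vector $\tilde x$ proportional to $g^{\mp1}z$. Note that if $p$ divides $z'$, then $p^2$ divides one of $z_0,z_n$, and the other is a unit. For the sign $+$ we find
$$\tilde x=\begin{cases}(p^2z_0,\ pz',\ z_n)&\text{if }p\nmid z_n,\\ (pz_0,\ z',\ z_n/p)&\text{if }p\mid z_n\text{ and }p\nmid z',\\ (z_0,\ z'/p,\ z_n/p^2)&\text{if }p\mid z_n\text{ and }p\mid z'.\end{cases}$$
Only in the first case is $\tilde x$ special. In the other two, (F2) gives $\lambda_i=1$ and $\lambda_i=1/p$. For the sign $-$ we find
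$$\tilde x=\begin{cases}(z_0,\ pz',\ p^2z_n)&\text{if }p\nmid z_0,\\ (z_0/p,\ z',\ pz_n)&\text{if }p\mid z_0\text{ and }p\nmid z',\\ (z_0/p^2,\ z'/p,\ z_n)&\text{if }p\mid z_0\text{ and }p\mid z'.\end{cases}$$
The first case is the wide one, and there $\lambda_i=p$. The vector $\tilde x$ is special exactly when $z$ is proportional to $e_n$ modulo $p^2$. For both signs, freeness thus depends only on the class of $z$ in $\Xi$. This proves (1), (2) and (3).

For (4), let $\nu\in L$ be a primitive normal of the hyperplane. If the hyperplane is in $\gamma g\cA$, then $\gamma^{-1}\nu$ is proportional to $(v_0,pv',p^2v_n)$ with $p\nmid v_0$. Hence $p$ divides $\langle\nu,\gamma e_0\rangle$. If it is in $\gamma g^{-1}\cA$, then $\gamma^{-1}\nu$ is proportional to $(p^2v_0,pv',v_n)$. This last vector is not divisible by $p^2$, as $p^2\nmid q(v)$. Hence $p$ divides $\langle\nu,\gamma e_n\rangle$. In either case, a uniformly distributed point of the quadric is confined to a hyperplane section.
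\end{proof}

Our colours will be $1,\dots,D$.

\medskip
\noindent\textbf{Local colourings.}
Up to $\Lambda$ on both sides, only finitely many $\gamma\in G$ satisfy $d(C,\gamma C)\leq2R$. By Theorem \ref{thm:bhw}, there is a finite-index subgroup $\Gamma_1<\Gamma$, fixing all the labels, such that $d(C,\gamma C)>2R$ for $\gamma\in\Gamma_1\setminus\Lambda$. The heights $t_x$ are bounded on $C$, so for large $p$ the set $C$ is more than $R$ away from the horoballs.

From now on, the \emph{walls} are the hyperplanes of all the $\cA_i$, together with the $\Gamma_1$--translates of $C$ (if $C\neq\emptyset$). They form a sparse family by Lemma \ref{lem:sparse}.

For $y\in X$, let $\sigma(y)$ be the union of the clusters $\sigma$ with $y\in V_\sigma^+$. By Lemma \ref{lem:clusters}(1), it is either empty or the largest such cluster. It contains every wall within distance $1$ of $y$, and only walls within distance $r$ of $y$. The sets $V_\sigma^+$ are closed and locally finite, so $\sigma(z)\subset\sigma(y)$ for $z$ near $y$.

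A \emph{formal hole} is a label $i\in I^+$ together with a choice of side for every hyperplane of $\cA_i$. Every hole is a formal hole. Let $F(y)$ be the finite set consisting of:
\begin{itemize}
\item the formal holes that choose the side containing $y$ for each of their hyperplanes not in $\sigma(y)$;
\item the labels $j\in I^-$ such that $\cA_j$ has a hyperplane in $\sigma(y)$;
\item the translate of $C$ in $\sigma(y)$, if there is one.
\end{itemize}
Then $F(z)\subset F(y)$ for $z$ near $y$, with equality if $\sigma(z)=\sigma(y)$. A label in $I^+$ with no hyperplane in $\sigma(y)$ contributes one element to $F(y)$. Any other label contributes at most $2^K$. Lemma \ref{lem:count} now gives the inequality on which the construction rests:
\begin{equation}\label{eq:room}
|F(y)|\leq N+O(N/p)\leq D.
\end{equation}

A \emph{local colouring} of a subset $W\subset X$ is a family of injections
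$$\kappa_y\colon F(y)\to\{1,\dots,D\},\qquad y\in W,$$
such that $\kappa_z$ is the restriction of $\kappa_y$ for all $z\in W$ sufficiently near $y$. Local colourings are the sections of a sheaf on $X$, and the symmetric group $\mathfrak S_D$ acts on them by permuting the colours. We shall construct one on all of $X$, starting from the horospheres.

\begin{lemma}\label{lem:horosphere}
Each horosphere $\partial B_x$ has a local colouring, invariant under a finite-index subgroup of the translations in $\Gamma_1$ that fix $x$, in which:
\begin{enumerate}
\item[(a)] the colours correspond bijectively to the owners at $x$; an owner in $I^-$ always receives its own colour, and so does the hole containing $B_x$ of an owner in $I^+$;
\item[(b)] every other formal hole receives the colour of a wide label.
\end{enumerate}
\end{lemma}

\begin{proof}
Identify $\partial B_x$ with $E_x$, and measure Euclidean distances in $E_x$. The walls in $\sigma(y)$ are hyperplanes through $x$, whose traces are within distance $p^2\sinh r\leq p^3$ of $y$. Assign the colours to the owners bijectively, as in (a). It remains to colour the formal holes whose label $i\in I^+$ is not free.

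The \emph{support} of such a formal hole is the set of $y\in\partial B_x$ for which it lies in $F(y)$. We consider only those with non-empty support. A trace of $\cA_i$ that separates two points of the support is within distance $p^3$ of one of them. Since $p^3\leq\ell/p$, Lemmas \ref{lem:traces} and \ref{lem:count}(3) show that the support has diameter $O(\lambda_i\ell)$.

Choose a finite-index group of translations under which no support meets a translate of itself. There are finitely many orbits of formal holes. We colour them one orbit at a time, treating those with $\lambda_i=1$ before those with $\lambda_i=1/p$. We give each the colour of a wide label, avoiding two kinds of colours.

First, we avoid the wide labels $j$ with a trace within distance $p^3$ of the support. Such a trace meets a fixed ball $\beta$ of radius $O(\ell)$. For any wide $j$, each ball of radius $p\ell$ meets $O(\log^2p)$ traces of $\cA_j$. So the translations $\tau\in\ell L_x$ for which $\tau^{-1}\beta$ meets a trace of $\cA_j$ have density $O(\log^2p/p)$. These translations lie in $\Gamma$ and permute the wide labels. Hence $o(N)$ wide labels are excluded.

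Second, we avoid the colours of the formal holes, already treated, whose supports meet the given one. The label $i'$ of such a formal hole satisfies $\lambda_{i'}\geq\lambda_i$. So only $O(\log^2p)$ traces of $\cA_{i'}$ come within distance $p^3$ of the given support. The formal hole is obtained from a cell cut out by these traces by switching sides for at most $K$ of them. This leaves $(\log p)^{O(1)}$ possibilities for each of the $O(N/p)$ labels $i'$. Again $o(N)$ colours are excluded.

There are $N-O(N/p)$ wide labels, so a colour is always available. The two rules make every $\kappa_y$ injective.
\end{proof}

Choose such a local colouring for one cusp vector in each $\Gamma_1$--orbit. By Theorem \ref{thm:bhw}, there is a finite-index subgroup $\Gamma'\triangleleft\Gamma_1$ whose cusp stabilisers preserve these colourings. Translating them to representatives of the $\Gamma'$--orbits, and extending equivariantly, we obtain a $\Gamma'$--invariant local colouring of $\partial X$.

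Only finitely many orbits of clusters occur as $\sigma(y)$. By passing to a deep congruence subgroup, we may also assume that an element of $\Gamma'$ preserving $\sigma(y)$ preserves each of its walls, and each side of each of its hyperplanes.

\begin{lemma}\label{lem:extend}
After replacing $\Gamma'$ by a finite-index subgroup, there is a $\Gamma'$--invariant local colouring of $X$ that satisfies \textup{(a)} and \textup{(b)} on every horosphere.
\end{lemma}

\begin{proof}
Let $U_0=\Hy^n$. For $1\leq m\leq K+1$, let
$$U_m=\bigcup_xB_x\ \cup\bigcup_{|\sigma|\geq m}V_\sigma^+,\qquad\text{so that}\qquad U_m\cap X=\partial X\cup\{y\in X:|\sigma(y)|\geq m\}.$$
The components of $U_m$ are simply connected and quasiconvex, by Lemma \ref{lem:clusters}(2). They fall into finitely many $\Gamma'$--orbits. The quotient of a component by its stabiliser is the union of a compact set and finitely many cusps of full rank. Hence the stabilisers are geometrically finite.

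We colour $U_m\cap X$ by downward induction on $m$. The case $m=K+1$ is the colouring of $\partial X$. Suppose that $\kappa$ is an invariant local colouring of $U_{m+1}\cap X$. This set is closed, and $X/\Gamma'$ is a compact metric space. So $\kappa$ extends invariantly to $O\cap X$, for some invariant open neighbourhood $O$ of $U_{m+1}$ in $U_m$.

On $O'=U_m\setminus U_{m+1}$ we have $|\sigma(y)|=m$. So $\sigma(y)$ and $F(y)$ are constant on each component of $O'$, and the stabiliser of the component acts trivially on $F(y)$. By \eqref{eq:room}, $O'$ has an invariant local colouring $\kappa'$. Any two injections of a set into $\{1,\dots,D\}$ differ by a permutation. Therefore $\kappa=\pi\kappa'$ on $O\cap O'$, for some invariant locally constant map $\pi\colon O\cap O'\to\mathfrak S_D$.

The map $\pi$ is the transition function of a principal $\mathfrak S_D$--bundle over $U_m/\Gamma'$. The components of $U_m$ are simply connected, so this bundle is given by homomorphisms from their stabilisers to $\mathfrak S_D$. The kernels are geometrically finite. By Theorem \ref{thm:bhw}, there is a finite-index subgroup $\Gamma''\triangleleft\Gamma'$ whose intersection with each stabiliser lies in the corresponding kernel.

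The bundle becomes trivial over $U_m/\Gamma''$. That is, there are locally constant $\Gamma''$--invariant maps $\alpha\colon O\to\mathfrak S_D$ and $\alpha'\colon O'\to\mathfrak S_D$ with $\alpha\pi=\alpha'$ on $O\cap O'$. Then $\alpha\kappa$ and $\alpha'\kappa'$ fit together to give a $\Gamma''$--invariant local colouring of $U_m\cap X$. Since $\alpha$ is constant on each horoball, (a) and (b) are preserved. Replace $\Gamma'$ by $\Gamma''$ and continue.
\end{proof}

\noindent\textbf{The colouring of holes and cuts.}
Let $\kappa$ be as in Lemma \ref{lem:extend}. A hole $Y$ belongs to $F(y)$ for all $y\in Y\cap X$. The label $j$ of a cut $H$ belongs to $F(y)$ for all $y\in H^+\cap X$. Both sets of points are connected, because $Y$ and $H^+$ are convex and meet each horosphere $\partial B_x$ in a Euclidean convex set. So $\kappa_y(Y)$ and $\kappa_y(j)$ are constant on them. We take these values as the colours of $Y$ and $H$.

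Two holes that meet do so at a point of $X$, and so (iii) is the injectivity of the maps $\kappa_y$. For (iv), consider the owner of the colour $k$ at $x$. If it is in $I^+$, its hole containing $B_x$ has colour $k$. If it is in $I^-$, its cuts through $x$ have colour $k$, and no other cuts through $x$ do. In that case (b) shows that a hole of colour $k$ can meet $B_x$ only if the owner is wide. Finally, $\kappa_y(C)$ is constant for $y\in C$, and it differs from the colour of every hole or cut containing $y$. Together with the choice of $\Gamma_1$, this gives (v) and proves Theorem \ref{thm:construction}. \qed

\end{document}
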